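\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Conj}[Th]{Conjecture}
\newtheorem{Prob}[Th]{Problem}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Self-avoiding tree-walks]{Self-avoiding tree-walks and the Graham--H\"aggkvist conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a reversible Markov chain without loops, whose transition probabilities are at most $1/t$, can be run along any tree with $t$ edges so that no state is repeated and every edge keeps exactly its stationary distribution. This gives an injective version of the entropy bound of Csikv\'ari and Lin. It also shows that every graph of minimum degree at least $t$ has a fractional decomposition into any tree with $t$ edges, which is best possible.

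Our main application is an asymptotic form of the Graham--H\"aggkvist conjecture. If $t$ is large and $D\geq(1+\eps)t$, then every $2D$-regular graph on $n$ vertices contains $(1-\eps)n$ edge-disjoint copies of every tree with $t$ edges. For trees of maximum degree at most $t^{0.99}$, we prove that every regular graph of degree at least $(1+\eps)t$ can be almost decomposed.
\end{abstract}

\maketitle

\section{Introduction}

All graphs in this paper are finite and simple. We write $e(G)$ for the number of edges of a graph $G$ and $d_v$ for the degree of a vertex $v$. An \emph{embedding} is an injective homomorphism. The numbers of homomorphisms and of embeddings from $T$ to $G$ are denoted by $\hom(T,G)$ and $\inj(T,G)$. Throughout, $T$ is a tree with $t\geq1$ edges, and $(m)_t=m(m-1)\cdots(m-t+1)$.

A \emph{Markov chain on $G$} is a stochastic matrix $P=(p_{uv})$ with $p_{uv}=0$ unless $uv\in E(G)$. It is \emph{reversible}, with stationary distribution $Q=(q_u)$, if $q_up_{uv}=q_vp_{vu}$ for all $u,v$. Put
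$$H(Q)=\sum_uq_u\log\frac1{q_u},\qquad H(P|Q)=\sum_{u,v}q_up_{uv}\log\frac1{p_{uv}}.$$

Csikv\'ari and Lin \cite{cl} call a homomorphism from a tree a \emph{tree-walk}. They proved that
\begin{equation}\label{CL}
\hom(T,G)\geq\exp\bigl(H(Q)+tH(P|Q)\bigr),
\end{equation}
and deduced bounds in terms of the largest eigenvalue and of the degree sequence, as well as Sidorenko's inequality for trees. The reason behind \eqref{CL} is that the chain defines a random tree-walk in which every edge of $T$ has the same distribution $(q_up_{uv})$.

Can such a tree-walk be made injective? For the simple random walk one can forbid backtracking and keep the edge distribution, as Alon, Hoory and Linial \cite{ahl} did. If all repetitions are forbidden greedily, then the distribution changes. Mubayi and Verstra\"ete \cite{mv} and Wilson \cite{wi} estimated this change in order to count embeddings, under the assumption that the degrees are much larger than $t$. Our first theorem says that no change is necessary.

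\begin{Th}\label{markov}
Let $P$ be a reversible Markov chain on $G$ with stationary distribution $Q$. Assume that all $p_{uv}\leq1/m$ for some integer $m\geq t$. Then there is a random embedding $\ph$ of $T$ into $G$ such that
$$\Pr(\ph(x)=u,\ \ph(y)=v)=q_up_{uv}$$
for every edge $xy$ of $T$ and all $u,v\in V(G)$. Moreover,
\begin{equation}\label{entropy}
\inj(T,G)\geq\frac{(m)_t}{m^t}\exp\bigl(H(Q)+tH(P|Q)\bigr).
\end{equation}
\end{Th}

The simple random walk on $K_{m+1}$ gives equality in \eqref{entropy} and shows that $m\geq t$ is needed. A \emph{fractional $T$-decomposition} of $G$ assigns nonnegative weights to the copies of $T$ so that each edge of $G$ receives total weight $1$.

\begin{Cor}\label{fractional}
Every graph of minimum degree at least $t$ has a fractional $T$-decomposition.
\end{Cor}

This contains the fractional relaxation of the following conjecture \cite{ha}.

\begin{Conj}[Graham--H\"aggkvist]\label{GH}
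The edge set of every $2t$-regular graph, and of every $t$-regular bipartite graph, can be partitioned into copies of $T$.
\end{Conj}

Thus a $2t$-regular graph on $n$ vertices should contain $n$ edge-disjoint copies of $T$. The case of $K_{2t+1}$ is Ringel's conjecture. Montgomery, Pokrovskiy and Sudakov proved that case first asymptotically \cite{mps1} and then for all large $t$ \cite{mps2}. Keevash and Staden \cite{ks} proved it for large $t$ in the more general setting of dense quasirandom graphs. At the other extreme, Conjecture~\ref{GH} holds when the girth exceeds the diameter of $T$; see \cite{ha,sn}. For arbitrary regular graphs, Montgomery, M\"uyesser, Pokrovskiy and Sudakov \cite{mmps} obtained an asymptotic result when $T$ is a path.

Our main result is an asymptotic form of the first half of Conjecture~\ref{GH}, with no restriction on the tree or on the graph.

\begin{Th}\label{main}
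For every $\eps>0$ there is a $t_0$ such that the following holds. If $T$ is a tree with $t\geq t_0$ edges and $D\geq(1+\eps)t$ is an integer, then every $2D$-regular graph on $n$ vertices contains at least $(1-\eps)n$ edge-disjoint copies of $T$.
\end{Th}

For $D=\lceil(1+\eps)t\rceil$ the copies cover all but an $O(\eps)$ fraction of the edges. Stars in complete graphs show that the factor $2$ cannot be dropped in general. It can be dropped if the tree has no vertex of very large degree.

\begin{Th}\label{small degree}
For every $\eps>0$ there is a $t_0$ such that the following holds. If $T$ is a tree with $t\geq t_0$ edges and maximum degree at most $t^{0.99}$, and $d\geq(1+\eps)t$, then every $d$-regular graph $G$ contains edge-disjoint copies of $T$ covering at least $(1-\eps)e(G)$ edges.
\end{Th}

The bound on $d$ is asymptotically optimal, as $K_t$ shows. For paths, Theorem~\ref{small degree} is the result of \cite{mmps}.

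In Section~\ref{avoid} we prove a coupling lemma, on which everything else rests. Section~\ref{chains} contains the proof of Theorem~\ref{markov} and a shift-invariant version of it for paths. Theorems~\ref{main} and~\ref{small degree} are proved in Section~\ref{packing}. Section~\ref{open} lists some questions that remain.

\section{The avoidance lemma}\label{avoid}

Let $\mathcal S$ be a finite set of \emph{states}, each carrying a \emph{label}. In the proof of Theorem~\ref{markov} every state is its own label. General labels are needed in Section~\ref{packing}.

\begin{Def}
Let $m$ be a positive integer. A distribution on $\mathcal S$ is \emph{$m$-spread} if it gives each label probability at most $1/m$. A random sequence $(Y_1,\dots,Y_k)$ with $k\leq m$ is \emph{$m$-spread} if, for every $j$, the conditional distribution of $Y_j$ given $Y_{<j}=(Y_1,\dots,Y_{j-1})$ is always $(m-j+1)$-spread.
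\end{Def}

\begin{Lemma}\label{one step}
Let $m\geq2$ and let $\mu,\nu$ be $m$-spread distributions. Then they have a coupling $\pi$ which vanishes on pairs with equal labels and satisfies
$$\pi(y,z)\leq\frac m{m-1}\,\mu(y)\nu(z).$$
\end{Lemma}

\begin{proof}
We use systematic sampling. Cut $[0,1)$ into half-open intervals of lengths $\mu(y)$, keeping intervals with the same label consecutive. Choose $U$ uniformly from $[0,1/m)$. The points $U+i/m$, where $0\leq i<m$, select a set $A$ of $m$ states with distinct labels, and $\Pr(y\in A)=m\mu(y)$. Independently obtain a set $C$ from $\nu$.

Fix a bijection between $A$ and $C$ which matches any two states with equal labels. Choose uniformly one of the $m(m-1)$ unmatched pairs in $A\times C$. Its coordinates are uniform on $A$ and on $C$, so their distributions are $\mu$ and $\nu$. A pair $(y,z)$ is chosen with probability at most $m\mu(y)\cdot m\nu(z)/(m(m-1))$.
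\end{proof}

\begin{Lemma}[Avoidance lemma]\label{avoidance}
Let $Y=(Y_1,\dots,Y_k)$ be an $m$-spread sequence with $k<m$, and let $Z$ have an $m$-spread distribution. Then $Y$ and $Z$ can be coupled so that no $Y_j$ has the label of $Z$ and
\begin{equation}\label{factor}
\Pr(Y_j=y\mid Y_{<j},Z)\leq\frac{m-j+1}{m-j}\Pr(Y_j=y\mid Y_{<j})
\end{equation}
for all $j$ and $y$. In particular, given $Z$, the sequence $Y$ is $(m-1)$-spread.
\end{Lemma}

\begin{proof}
We reveal $Y$ term by term, and maintain an $(m-j)$-spread distribution $\nu_j$ depending on $Y_1,\dots,Y_j$. Let $\nu_0$ be the distribution of $Z$. Let $\mu_j$ be the conditional distribution of $Y_j$ given $Y_{<j}$. Both $\mu_j$ and $\nu_{j-1}$ are $(m-j+1)$-spread. Couple them by Lemma~\ref{one step}, choosing the coupling $\pi_j$ by a fixed rule, and put
$$\nu_j(z)=\frac{\pi_j(Y_j,z)}{\mu_j(Y_j)}\leq\frac{m-j+1}{m-j}\,\nu_{j-1}(z).$$
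Then $\nu_j$ is $(m-j)$-spread and vanishes on the labels of $Y_1,\dots,Y_j$. Finally, sample $Z$ from $\nu_k$.

Since $\E(\nu_j\mid Y_{<j})=\nu_{j-1}$, the conditional distribution of $Z$ given $Y_1,\dots,Y_j$ is $\nu_j$. In particular, $Z$ has distribution $\nu_0$. By Bayes' formula, the left side of \eqref{factor} equals $\pi_j(y,Z)/\nu_{j-1}(Z)$, which gives the required bound.
\end{proof}

\section{Markov chains and embeddings}\label{chains}

\subsection{Trees}

We follow the two recursions of the Tree-walk algorithm of \cite{cl}: splitting the tree at its root, and deleting a root which is a leaf. The same two steps occur in GPT-6 Astra's permutation proof of the Erd\H os--S\'os conjecture; see \cite{wo}.

\begin{proof}[Proof of Theorem~\ref{markov}]
We may delete the vertices with $q_u=0$. We prove the following statement by induction on $k\leq m$.

\emph{Let $T'$ be a tree with $k$ edges and root $x_0$. There are an ordering $x_1,\dots,x_k$ of its other vertices, in which each $x_j$ comes after its parent $x_j^-$, and for each $u$ a distribution $\Pi_u$ on embeddings with $\ph(x_0)=u$, such that}
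\begin{equation}\label{greedy}
\Pi_u\bigl(\ph(x_j)=v\mid\ph(x_1),\dots,\ph(x_{j-1})\bigr)\leq\frac m{m-j+1}\,p_{\ph(x_j^-),v}.
\end{equation}
\emph{Moreover, under $\sum_uq_u\Pi_u$ every edge has distribution $(q_up_{uv})$.}

The case $k=0$ is trivial. Note that \eqref{greedy} makes the sequence $(\ph(x_j))_{j\geq1}$ $m$-spread.

\medskip\noindent\textbf{Case 1: the root has degree at least two.}
Split $T'$ at $x_0$ into smaller rooted trees with $k_1$ and $k_2$ edges. Fix $u$, and let $Y=(Y_1,\dots,Y_{k_1})$ and $Z=(Z_1,\dots,Z_{k_2})$ be the sequences given by induction. We couple $Y$ with $Z_1,Z_2,\dots$ in turn. Given $Z_{<i}$, both the sequence $Y$ and the distribution of $Z_i$ are $(m-i+1)$-spread, and $k_1<m-i+1$. So we can couple these conditional distributions by Lemma~\ref{avoidance}.

In the end $Y$ and $Z$ are disjoint and retain their own distributions. The factors in \eqref{factor} telescope, and turn the denominator $m-j+1$ in the bound \eqref{greedy} for $Y_j$ into $m-k_2-j+1$. Hence the ordering in which $Z$ precedes $Y$ is suitable.

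\medskip\noindent\textbf{Case 2: the root is a leaf.}
Let $x_1$ be its neighbor. Choose $u'$ according to $Q$, and embed $T'-x_0$ by induction with $\ph(x_1)=u'$. Let $Y$ be the sequence of the other $k-1$ images. Given $u'$, use Lemma~\ref{avoidance} to couple $Y$ with a vertex $Z$ of distribution $(p_{u'v})_v$. Put $\ph(x_0)=Z$. This gives an embedding in which every edge has the required distribution.

Let $\Pi_u$ be its distribution given $Z=u$. By reversibility, $\ph(x_1)$ has distribution $(p_{uv})_v$ under $\Pi_u$. This is \eqref{greedy} for $j=1$, and \eqref{factor} gives it for $j>1$. The induction is complete.

\medskip
Now take $T'=T$. By \eqref{greedy}, an embedding $\ph$ has probability at most
$$\frac{m^t}{(m)_t}\,q_{\ph(x_0)}\prod_{j=1}^tp_{\ph(x_j^-),\ph(x_j)}.$$
Take the negative logarithm and average, using the known distribution of each edge. The entropy of $\ph$ is then at least the logarithm of the right side of \eqref{entropy}. It is also at most $\log\inj(T,G)$.
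\end{proof}

\begin{proof}[Proof of Corollary~\ref{fractional}]
Apply Theorem~\ref{markov} with $p_{uv}=1/d_u$, $q_u=d_u/(2e(G))$ and $m=t$. Every edge of $G$ lies in the random copy with probability $t/e(G)$.
\end{proof}

\subsection{Paths}

For paths we can drop reversibility, and we obtain shift invariance as well.

\begin{Lemma}\label{stationary}
Let $P$ be a Markov chain on labeled states with a positive stationary distribution $Q$, and let $P^*$ be its time reversal. Assume that all rows of $P$ and $P^*$ are $m$-spread, and that every transition changes the label. Then for $k\leq m$ there is a random sequence $(\xi_0,\dots,\xi_k)$ with distinct labels such that
\begin{itemize}
\item[(i)] blocks of consecutive terms of equal length have equal distributions;
\item[(ii)] $\Pr(\xi_j=\omega,\ \xi_{j+1}=\omega')=Q(\omega)P(\omega,\omega')$;
\item[(iii)] $\Pr(\xi_j=\omega\mid\xi_0,\dots,\xi_{j-1})\leq\frac m{m-j+1}P(\xi_{j-1},\omega)$.
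\end{itemize}
\end{Lemma}

\begin{proof}
We define the distribution $\Lambda_k$ of the sequence recursively, starting with $\Lambda_0=Q$. To obtain $\Lambda_{k+1}$, sample $(\xi_1,\dots,\xi_{k+1})$ from $\Lambda_k$. Given $\xi_1$, use Lemma~\ref{avoidance} to couple $(\xi_2,\dots,\xi_{k+1})$ with a state $\xi_0$ of distribution $P^*(\xi_1,\cdot)$. Distinctness, (ii) and (iii) follow as in Case~2 above.

Deleting the first term from $\Lambda_{k+1}$ gives $\Lambda_k$. For (i) it remains to show that deleting the last term does too. This is clear for $k=0$. For $k\geq1$, the sequence $(\xi_1,\dots,\xi_k)$ has distribution $\Lambda_{k-1}$ by induction. Given this sequence, $\xi_0$ has the distribution $\nu_{k-1}$ from the proof of Lemma~\ref{avoidance}. That distribution is computed by a fixed rule, without reference to $\xi_{k+1}$. So it is the one used in the construction of $\Lambda_k$.
\end{proof}

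\section{Packing trees in regular graphs}\label{packing}

We shall remove random copies of $T$ from $G$ one at a time. Each copy uses each remaining edge with at most a prescribed probability, and we discard further edges so that this probability is attained exactly. The remaining graph then looks like a random subgraph of $G$. Such equalizing coin flips are familiar from the semi-random method; see \cite{mr}.

The main difficulty comes from long paths in $T$. Small errors made at each step would accumulate along them. Theorem~\ref{markov} does not apply directly either, because the remaining degrees fall below $t$. We therefore form many disjoint short paths from random matchings, and walk from one to the next by Lemma~\ref{stationary}. The idea of joining such short paths by reserved edges appears in \cite{mmps}.

Fix $0<\eps\leq1/100$ and put $t'=\lceil(1+20\eps)t\rceil$. By Petersen's $2$-factor theorem, Theorem~\ref{main} follows once we find $(1-4\eps)n$ edge-disjoint copies of $T$ in a $d$-regular graph $G$ on $n$ vertices, where $d=2t'$.

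Asymptotic notation refers to $t\to\infty$. It may depend on $\eps$, but is uniform in $T$, $G$ and $n$. A probability is \emph{negligible} if it is $\exp(-\Omega(\log^2t))$. Put
$$\Delta=t^{0.995},\quad\theta=t^{-0.001},\quad s_1=\lceil\log^2t\rceil,\quad s_2=\lceil t^{0.01}\rceil,\quad R=\lceil2s_1^{12}\log_2t\rceil.$$

\subsection{The parts of the tree}

Root $T$ arbitrarily. Let $S$ be the smallest subtree containing the root and all vertices with more than $\Delta$ children. These vertices, together with the vertices having at least two children in $S$, are the \emph{hubs}. Their number $h$ is $O(t^{0.005})$. Deleting the hubs from $S$ leaves at most $h$ downward paths, which we call \emph{inner chains}.

For each vertex outside $S$ that has children, mark the edge to one child with the most descendants. The marked edges partition $V(T)\setminus V(S)$ into downward paths. Any downward path of $T$ meets at most $1+\log_2t$ of them. Whenever one of these paths has more than $s_1^{12}$ vertices, all its vertices except the top one form an \emph{outer chain}. The \emph{parameter} of a chain is $s_1$ if it is outer and $s_2$ if it is inner.

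The children of hubs outside $S$ are called \emph{satellites}. A vertex which is not a hub, a satellite or a chain vertex is \emph{ordinary}. Its \emph{rank} is the number of ordinary vertices on the path from the root to it, itself included. All ranks are at most $R$, and the parent of an ordinary vertex has at most $\Delta$ children. The parent of the top vertex of a chain lies in no chain.

Color an edge of $T$ \emph{yellow}, \emph{black}, \emph{red} or \emph{blue} according as its lower end is a hub, a satellite, an ordinary vertex or a chain vertex. Let $t_\kappa$ be the number of edges of color $\kappa$. For a hub $x$ let $c_x$ be the number of its satellites. Put
$$B=\sum_x\left(c_x+\frac{\eps t}h\right)=t_{\rm black}+\eps t.$$

\subsection{Preparing the graph}

Choose a prime $\ell\equiv3\pmod4$ with $\ell=\Theta(t^{0.1})$. Let $J_0\subset\mathbb Z_\ell$ be the set of quadratic nonresidues. For the hubs $x$, choose disjoint sets $J_x$ of nonzero quadratic residues such that
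$$|J_x|=\left\lfloor\frac{\ell-1}2\cdot\frac{c_x+\eps t/h}B\right\rfloor$$
and
\begin{equation}\label{paley}
|J\cap(J_0+\delta)|=\left(\tfrac12+o(1)\right)|J|\qquad\text{for all }\delta\neq0,
\end{equation}
where $J$ is $J_0$ or any $J_x$. This is possible. Indeed, \eqref{paley} is classical for the set of all residues and for $J_0$. It passes to random subsets of size $\Omega(\ell/h)$ by Chernoff's inequality.

Put each vertex of $G$ independently into one of the sets $W$ and $V_b$, $b\in\mathbb Z_\ell$. The probabilities are $\eps$ for $W$ and $(1-\eps)/\ell$ for each $V_b$. Color the edges inside $W$ \emph{green}. Give every other edge independently at most one of the colors yellow, black, red and blue, with respective probabilities
$$\eps,\qquad(1+2\eps)\frac B{t'},\qquad\frac{t_{\rm red}}{t'}+\eps,\qquad\frac{t_{\rm blue}}{t'}+\eps.$$
Their sum is less than $1$. Direct each red edge at random. Finally, uncolor the red and blue edges lying inside a set $V_b$.

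A \emph{token} is a pair $(x,v)$, where $x$ is a hub and $v\in V(G)$. The \emph{pool} initially consists of all tokens and all yellow, red, blue and green edges. From now on, an edge of one of these four colors means such an edge which is still in the pool.

Put $N=(1-2\eps)nd/(2t')$. We perform rounds $i=0,1,\dots,\lfloor(1-\eps)N\rfloor-1$. In round $i$ we write $p=1-i/N$ and $p'=1-\eps i/N$. The \emph{quota} of a green edge is $\eps/(p'N)$, and that of any other element of the pool is $1/(pN)$. A round has three steps.
\begin{enumerate}
\item Choose cells and strands with fresh randomness, as in Section~\ref{cells}.
\item Attempt to construct an embedding $\ph$, as in Section~\ref{attempt}. If the attempt succeeds, then it \emph{uses} the edges of the copy and the tokens $(x,\ph(x))$. These are removed from the pool.
\item Discard unused elements of the pool independently, so that each element is removed in this round with probability exactly its quota.
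\end{enumerate}
The probabilities in the last step are conditional on the earlier rounds. Lemma~\ref{quota} will show that this step is possible.

We define the \emph{density} $\rho$ of a color in round $i$. It is $p'$ for green and the initial probability for black. It is $p$ times the initial probability for yellow and blue, and $p/2$ times the initial probability for red. All these densities are $\Omega(1)$.

\subsection{Cells and strands}\label{cells}

Choose $a\in\mathbb Z_\ell$ uniformly and put $F=\bigcup_{j\in J_0}V_{a+j}$. We define disjoint vertex sets called \emph{cells}. Each has a nominal \emph{density} $\mu$.
\begin{itemize}
\item Assign each vertex of $V_a$ to a uniformly random hub. The cell of a hub $x$ consists of the vertices $v$ assigned to it for which $(x,v)$ is in the pool. Its density is $(1-\eps)p/(\ell h)$.
\item The satellites of $x$ share the cell $\bigcup_{j\in J_x}V_{a+j}$, of density $(1-\eps)|J_x|/\ell$.
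\item The ordinary vertices of one rank share a cell. If there are $M$ of them, its density is $(1+4\eps)M/d+\eps/R$.
\item A chain with $\lambda$ vertices and parameter $s$ has cells $U_{g,j}$ for $1\leq g\leq s^3$ and $1\leq j\leq s$. They have equal densities, with sum $(1+4\eps)\max(\lambda,s^{12})/d$. The sets $L_j=\bigcup_gU_{g,j}$ are its \emph{layers}, and $L_1,L_s$ are its \emph{end layers}.
\end{itemize}
The cells in end layers are taken from $W$, which has density $\eps$. The other cells of the last two kinds are taken from $F$, which has density $(1-\eps)|J_0|/\ell$. Each vertex of $W$ or $F$ independently joins at most one such cell, with probability equal to the ratio of the densities. There is enough room: the end layers have total density $O(1/s_1)$, and the cells in $F$ have total density at most
\begin{equation}\label{room}
(1+4\eps)\frac td+\eps+o(1)<\frac12-2\eps.
\end{equation}

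For $x\in V(T)$ let $U_x$ be its cell or, if $x$ is in a chain, the union of the cells of that chain. Let $\mu_x\geq1/d$ be the density of $U_x$. We give the root a \emph{virtual parent}, joined to it by a yellow edge, with the additional cell $V(G)$ of density $1$. The virtual edge will not be part of the copy.

Consider a chain with parameter $s$ and total density $\mu$. Put $b=\rho_{\rm blue}\mu d/s^4=\Omega(s^8)$. For each $g$ and $j<s$, take the blue bipartite graph between $U_{g,j}$ and $U_{g,j+1}$, and delete its vertices of degree greater than $(1+s^{-2})b$. By K\H onig's theorem, the rest splits into $\lceil(1+s^{-2})b\rceil$ matchings. Choose one uniformly, independently for all $g,j$. A \emph{strand} is a path of chosen edges which runs through all $s$ layers. The strands are vertex-disjoint.

Two cells are \emph{linked} in a color if the embedding may use an edge of that color between them. The links are the following. If $xy$ is an edge of $T$ not lying inside a chain, or the virtual edge, then the cells of $U_x$ are linked to those of $U_y$ in the color of $xy$. Within a chain, $U_{g,j}$ is linked to $U_{g,j+1}$ in blue, and the cells of $L_1$ are linked to those of $L_s$ in green. In a red link we count only edges directed from the side of the parent to the side of the child.

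Let $N'(v)$ be the set of neighbors of $v$ in $G$ outside $W$, and let $N^+(v)$ be the set of its red out-neighbors outside $W$.

\begin{Def}
A vertex $v$ is \emph{typical} if it has the following properties.
\begin{itemize}
\item[(T1)] If a cell containing $v$ is linked to a cell $U$ of density $\mu$ in a color of density $\rho$, then $v$ has $(1\pm\eta)\rho\mu d$ neighbors of this color in $U$. Here $\eta=s_1^{-2}$ if $U$ belongs to an outer chain. Otherwise $\eta=\theta$ for red, and $\eta=s_2^{-2}$ for the other colors.
\item[(T2)] For every $v'\neq v$,
\begin{align*}
|N^+(v)\cap N'(v')|&=\rho_{\rm red}|N'(v)\cap N'(v')|\pm\theta d,\\
|N^+(v)\cap N^+(v')|&=\rho_{\rm red}^2|N'(v)\cap N'(v')|\pm\theta d.
\end{align*}
\item[(T3)] Consider any chain, with parameter $s$. If $v$ is in the cell of the parent of the chain, then all but a $4/s$ fraction of its blue neighbors in the layers lie on strands. If $v$ is in an end layer, then the same holds for its green neighbors in the other end layer.
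\end{itemize}
A vertex is \emph{good} if it and all its neighbors in $G$ are typical. Otherwise it is \emph{bad}.
\end{Def}

\subsection{Embedding one copy}\label{attempt}

The attempt is abandoned as soon as a vertex is placed on a bad vertex. Below, the event $\ph(x)=v$ includes the requirement that $x$ is actually placed. Note that every vertex of $T$ that is placed lands on a typical vertex, because the image of its parent is good.

\begin{Lemma}\label{one copy}
Fix any pool, cells and strands, and let $\beta n$ be the number of bad vertices. There is a random attempt, with $\ph(x)\in U_x$, which has the following properties.
\begin{itemize}
\item[(a)] $\Pr(\ph(x)=v)\leq(1+o(1))/(\mu_xn)$ for all $x$ and $v$.
\item[(b)] An edge $xy$ not inside a chain goes to an edge of its own color. If this color has density $\rho$, then
$$\Pr(\ph(x)=u,\ \ph(y)=v)\leq\frac{1+o(1)}{\rho\mu_x\mu_ynd}.$$
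\item[(c)] An edge $xy$ inside a chain with parameter $s$ goes to an edge of a strand or to a green edge between the end layers. The probability in \textup{(b)} is at most $(1+o(1))/(2\mu_xn)$ in the first case, and $O(s/(\mu_x^2nd))$ in the second.
\item[(d)] The attempt is abandoned with probability $O(\beta t^2)+o(1)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Place the virtual parent uniformly in $V(G)$. Then embed $S$ from the top down, then the satellites, and then the ordinary vertices, one rank at a time. Embed each outer chain directly after the step that places its parent. Distinct sets $U_x$ are disjoint, so it suffices to ensure injectivity within each step.

Let $x$ be the parent of $y$, where $xy$ is not inside a chain. We shall arrange that, given the earlier steps, $y$ goes to each neighbor of $\ph(x)$ of the appropriate color in $U_y$ with probability at most
\begin{equation}\label{step}
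\frac{1+\gamma}{\rho\mu_yd}
\end{equation}
for a small $\gamma$. Suppose that $\Pr(\ph(x)=u)\leq A/(\mu_xn)$ for all $u$. Summing over the neighbors $u\in U_x$ of a typical vertex $v$ and using (T1), we get
\begin{equation}\label{transfer}
\Pr(\ph(y)=v)\leq\frac{A(1+\gamma)(1+\eta)}{\mu_yn},
\end{equation}
where $\eta$ is the tolerance for the cells of $U_x$.

\medskip\noindent\textbf{Hubs and satellites.}
A hub goes to a uniformly random yellow neighbor, in its cell, of the image of its parent. The satellites of a hub $x$ go by a uniformly random injection to the black neighbors of $\ph(x)$ in their cell. By (T1) there are
$$(1+o(1))(1+2\eps)(1-\eps)(c_x+\eps t/h)\geq c_x$$
such neighbors. In both cases $\gamma=O(s_2^{-2})$.

\medskip\noindent\textbf{Ordinary vertices.}
Consider a rank with $M$ vertices, whose cell $U$ has density $\mu$, and write $\rho=\rho_{\rm red}$. Suppose that the distinct images $u_1,u_2,\dots$ of the parents need $m_1,m_2,\ldots\leq\Delta$ children. Put
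$$f=\frac1\rho\sum_jm_j\mathbf 1_{N^+(u_j)},\qquad f'=\sum_jm_j\mathbf 1_{N'(u_j)}.$$
Then $f'\leq M\leq(1-2\eps)\mu d$. The vectors $\rho^{-1}\mathbf 1_{N^+(u_j)}-\mathbf 1_{N'(u_j)}$ have squared norm $O(d)$. By (T2), their pairwise inner products are $O(\theta d)$. Hence
$$\sum_v\bigl(f(v)-f'(v)\bigr)^2=O(\Delta Md+\theta M^2d)=O(\theta t^3).$$

Call $v$ \emph{overloaded} if $f(v)>(1-\eps)\mu d$. Since $\mu d=\Omega(t/R)$, there are $O(\theta R^2t)$ overloaded vertices. They form an $O(\theta R^3)$ fraction of each set $N^+(u_j)\cap U$. Give each child of $u_j$ the uniform distribution on the rest of this set. This satisfies \eqref{step} with $\gamma=O(\theta R^3)$. The total probability assigned to a vertex $v$ which is not overloaded is at most $(1+\gamma)f(v)/(\mu d)\leq1$. By the Birkhoff--von Neumann theorem, there is a random injection with these marginals.

\medskip\noindent\textbf{Chains: the construction.}
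Let $y_1,\dots,y_\lambda$ be a chain with parent $x$, parameter $s$ and total density $\mu$. Let $\Gamma$ be the green graph between $L_1$ and $L_s$, without the edges that join the two ends of a strand. Put
$$m=\lfloor(1-s^{-2})p'\mu d/s\rfloor-1.$$
A typical vertex has degree between $m$ and $(1+3s^{-2})m$ in $\Gamma$. Enlarge $\Gamma$ by identifying each vertex of degree less than $m$ with one vertex of its own new copy of $K_{m+1}$. The new vertices are declared bad, and they have no typical neighbors. Now all degrees $d_\Gamma(v)$ are at least $m$.

A \emph{state} is a strand with one of its two directions, or a single vertex of $\Gamma$. Its label is the strand containing it, if there is one, and the vertex itself otherwise. A directed strand has weight $w=1$. A single vertex $v$ has weight $d_\Gamma(v)/m-1$ if it is an end of a strand, and $d_\Gamma(v)/m$ otherwise. We omit states of weight zero. For each $v\in V(\Gamma)$, the states beginning at $v$ have total weight $d_\Gamma(v)/m$, and so do the states ending at $v$.

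From a state ending at $u$, move to a uniformly random neighbor $v$ of $u$ in $\Gamma$, and choose a state beginning at $v$ with probability proportional to its weight. For such states $\omega,\omega'$ we have
$$w(\omega)P(\omega,\omega')=\frac{m\,w(\omega)w(\omega')}{d_\Gamma(u)d_\Gamma(v)}.$$
Summing over $\omega$ shows that $w$ is stationary. The reversed chain has the same description, with beginnings and ends interchanged. A vertex of $\Gamma$ and its neighbors all have different labels. So Lemma~\ref{stationary} applies, and we use it with $k=\lfloor(1-\eps)m\rfloor$.

Send $y_1$ to a uniformly random blue neighbor of $\ph(x)$ on a strand. By (T1) and (T3), this satisfies \eqref{step} with $\gamma=O(1/s)$. Let $\xi_0$ be that strand with a random direction. Sample $\xi_1,\dots,\xi_k$ from Lemma~\ref{stationary}, conditionally on $\xi_0$. Their concatenation is a path, since the labels are distinct. Send $y_2,\dots,y_\lambda$, in order, to the vertices following $\ph(y_1)$ on this path. Abandon the attempt if the path is too short.

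From a state ending at a good vertex, $P$ moves to a single vertex with probability $O(1/s)$, by (T3) and the degree bounds. By part (iii) of Lemma~\ref{stationary}, the same holds for the sequence $(\xi_j)$ given its past, as $m/(m-k)\leq1/\eps$. Hence the probability of choosing more than $\eps k$ single vertices before meeting a bad vertex is at most $2^kO(1/s)^{\eps k}$, which is negligible. If at most $\eps k$ of $\xi_1,\dots,\xi_k$ are single vertices, then these states contain at least
$$(1-\eps)ks\geq(1-o(1))(1-\eps)^3(1+4\eps)\lambda\geq\lambda$$
vertices. So abandonment for lack of length has negligible probability.

\medskip\noindent\textbf{Chains: the marginals.}
Let $A$ be as in \eqref{transfer}. Each directed strand, with each position on it, is the starting point with probability at most
$$\alpha=\frac{A(1+O(1/s))}{2\mu n}.$$
We claim that, for every $\tau$, the vertex $y_\tau$ goes to a given position of a given state $\omega$ with probability at most $\alpha w(\omega)$.

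Let $\Pr_0$ denote the unconditioned distribution in Lemma~\ref{stationary}, and let $w_0$ be the total weight. Let $E_j$ be the event that $\xi_j=\omega$ and that going back $\tau-1$ vertices from the given position ends in $\xi_0$. On $E_j$ the required starting position is determined by the sequence. Therefore the probability in question is at most
$$\alpha w_0\sum_{j=0}^k\Pr\nolimits_0(E_j).$$
The event $E_j$ depends only on $\xi_0,\dots,\xi_j$. By shift invariance, it has the same probability as the event that $\xi_k=\omega$ and that going back $\tau-1$ vertices ends in $\xi_{k-j}$. These events are disjoint for different $j$. So the sum is at most $w(\omega)/w_0$, which proves the claim.

The same argument, applied to two consecutive states, shows that $y_\tau y_{\tau+1}$ passes from $\omega$ to $\omega'$ with probability at most $\alpha w(\omega)P(\omega,\omega')$. Thus $y_\tau y_{\tau+1}$ goes to a given directed edge of a strand with probability at most $\alpha$, and to a given directed green edge with probability at most $\alpha/m$. The states through a typical vertex have total weight at most $2+3s^{-2}$. Consequently,
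$$\Pr(\ph(y_\tau)=v)\leq\frac{A(1+O(1/s))}{\mu n}\qquad\text{for every }\tau.$$

\medskip\noindent\textbf{Collecting the errors.}
A downward path of $T$ meets $O(h)$ hubs, satellites and inner chains. It meets $O(\log t)$ outer chains and at most $R$ ordinary vertices. The product of all error factors along it is
$$\exp\left(O\left(\frac h{s_2}+\frac{\log t}{s_1}+\theta R^4\right)\right)=1+o(1).$$
This proves (a), (b) and (c). Summing (a) over all $x$ and all bad $v$ gives (d), since $\mu_x\geq1/d$.
\end{proof}

\subsection{The quotas are respected}

\begin{Lemma}\label{quota}
Whatever the outcome of the earlier rounds, each element of the pool is used with probability at most its quota. Moreover, a given yellow or blue edge is used as the image of an edge at a hub with probability at most $t^{-1/2}/n$.
\end{Lemma}

\begin{proof}
We average the bounds of Lemma~\ref{one copy} over the cells and strands.

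If $(x,v)$ is in the pool, then $v\in U_x$ with probability at most $1/(\ell h)$. By (a), this token is used with probability at most $(1+o(1))/((1-\eps)pn)\leq1/(pN)$.

There are at most $2h$ yellow or blue edges $xy$ of $T$ at hubs. For these, conditioning on $a$ gives $\Pr(u\in U_x,\ v\in U_y)=O(\ell\mu_x\mu_y)$. By (b), their total contribution to a given edge $uv$ is $O(h\ell/(nd))\leq t^{-1/2}/n$. This proves the second assertion and settles the yellow edges.

A green edge joins the end layers of a given chain with probability $O(\mu^2/s^2)$. By (c), it is used with total probability $O(t/(s_1nd))=o(1/n)$.

Now let $uv$ be red or blue. Its ends do not lie both in $W$ or both in one $V_b$. Let $xy$ be an edge of $T$ of the same color, not inside a chain, where the parent $x$ is not a hub. We claim that
\begin{equation}\label{pair}
\Pr(u\in U_x,\ v\in U_y)\leq(1+o(1))\frac{\mu_x\mu_y}{(1-\eps)^2}.
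\end{equation}
A vertex outside $W$ lies in $U_x$ with probability at most $\mu_x/(1-\eps)$. A vertex of $W$ does so with probability $O(\mu_x/s_1)$. The same holds for $U_y$. If $u$ or $v$ is in $W$, then the two events are independent. If $u\in V_b$ and $v\in V_{b'}$, then by \eqref{paley}
$$\Pr(b-a\in J,\ b'-a\in J_0)=(1+o(1))\frac{|J|}\ell\cdot\frac{|J_0|}\ell,$$
and the two events are independent given $a$. This proves \eqref{pair}. Together with (b) it gives
\begin{equation}\label{edge}
\Pr(\ph(x)=u,\ \ph(y)=v)\leq\frac{1+o(1)}{(1-\eps)^2\rho nd}.
\end{equation}

The same bound holds for an edge $xy$ inside a chain. Indeed, by the argument for \eqref{pair}, the blue edge $uv$ joins two consecutive cells of the chain with probability at most $(1+o(1))2\mu^2/((1-\eps)^2s^4)$. It is then chosen for a matching with probability at most $s^4/(\rho\mu d)$. Multiplying by the bound in (c), we obtain \eqref{edge}.

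Finally, sum \eqref{edge} over the red edges of $T$, or over the blue edges of $T$ in both directions. In either case, $uv$ is used with probability at most
$$\frac{(1+o(1))2t'}{(1-\eps)^2pnd}+o(1/n)=\left(\frac{1-2\eps}{(1-\eps)^2}+o(1)\right)\frac1{pN}\leq\frac1{pN}.\qedhere$$
\end{proof}

Hence the process is well defined. If an element has quota $r$ and is used with probability $r'$, then we discard it with probability $(r-r')/(1-r')\leq r$ when it is not used.

\subsection{Bad vertices are rare}

We use Freedman's inequality \cite{fr}. Suppose that a martingale has increments bounded by $K$ in absolute value, and that the sum of their conditional variances is at most $\sigma^2$. Then it deviates from its initial value by at least $z$ with probability at most $2\exp(-z^2/(2\sigma^2+2Kz))$.

\begin{Lemma}\label{pool}
Fix the initial partition and coloring. Let $\mathcal Z$ be a family of at most $d$ disjoint $j$-element subsets of the initial pool, where $j\in\{1,2\}$ and no element is green. Assume that a copy can use elements of at most $K\geq1$ members. If $j=2$, assume also that in each round, given the past, both elements of any one member are used with probability at most $t^{-1/2}/n$.

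Let $t^{2/3}\leq z\leq t$. Then at the start of a given round, the number of members contained in the pool is $p^j|\mathcal Z|\pm z$, except with probability $2\exp(-\Omega(z^2/(Kt)))$. For single green edges the same holds with $p'$ in place of $p$.
\end{Lemma}

\begin{proof}
Let $X_i$ be this number at the start of round $i$, and let $p_i$ be the corresponding value of $p$ or $p'$. The quota is $r=1-p_{i+1}/p_i=O(1/n)$. A member still in the pool is lost with probability $r$ if $j=1$, and with probability $2r-O(t^{-1/2}/n)$ if $j=2$. In either case this is $1-(1-r)^j+O(t^{-1/2}/n)$. Writing $Y_i=X_i-X_{i+1}$, we obtain
$$\frac{X_{i+1}}{p_{i+1}^j}-\frac{X_i}{p_i^j}=\frac{\E(Y_i\mid\text{past})-Y_i}{p_{i+1}^j}+O(\sqrt t/n).$$
The error terms sum to $O(\sqrt t)=o(z)$.

Expose each round in stages: first the copy, and then the discards, one member at a time. The copy destroys at most $K$ members, and $O(t/n)$ on average. Given the copy, the discards destroy members independently, again $O(t/n)$ on average. So the resulting martingale has increments $O(K)$, and its conditional variances sum to $O(Kt/n)$ in each round. There are $O(n)$ rounds, and Freedman's inequality applies.
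\end{proof}

\begin{Lemma}\label{rare}
The probability that a given vertex is bad in a given round is negligible.
\end{Lemma}

\begin{proof}
A union bound over polynomially many events in $t$ preserves negligibility. So it is enough to check each instance of (T1)--(T3) at one vertex $v$, for a fixed value of $a$.

\medskip\noindent\textbf{Property (T1).}
Let $U^*$ be the set from which the cell $U$ is taken. It is $W$, $F$, $V_a$, a satellite cell or $V(G)$, and has density $\Omega(t^{-0.1})$. We follow the edges of the relevant color between $v$ and $U^*$ through three stages.

First consider the initial partition and coloring. By Chernoff's inequality, the number of these edges is within a factor $1\pm O(t^{-0.1})$ of its nominal value, except with probability $\exp(-\sqrt t)$. The uncoloring inside the sets $V_b$ matters only when $U^*=F$, where it has relative effect $O(1/\ell)$.

Next apply Lemma~\ref{pool} to these edges. If $U$ is the cell of a hub $x$, then pair each edge $vu$ with the token $(x,u)$. This is allowed by Lemma~\ref{quota}. Black edges are not in the pool, so for them we track only the tokens, if any. Except for red edges leaving $v$, we may take $K=O(h)$ and $z=t^{0.8}$. This gives relative error $O(t^{-0.1})$ and failure probability at most $\exp(-\sqrt t)$. For red edges leaving $v$ we have $U^*=F$, and we take $K=\Delta$ and $z=\theta t/\log t$. This gives relative error $o(\theta)$ and negligible failure probability.

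Finally, if $U\neq U^*$, then the remaining neighbors join $U$ independently. Chernoff's inequality gives relative error $\eta/2$, except with probability $2\exp(-\Omega(\eta^2\mu d))$. This is negligible. Indeed, $\mu d\geq s^8$ for a cell of a chain with parameter $s$, and $\mu d=\Omega(t/(\ell h))$ for all other cells.

We record that for a blue link inside a chain the total failure probability is $\exp(-\Omega(s^4))$.

\medskip\noindent\textbf{Property (T2).}
Only the at most $d^2$ vertices $v'$ with a common neighbor with $v$ need attention. Initially the two estimates hold with error $O(t^{0.9})$, except with negligible probability. Apply Lemma~\ref{pool} to the red edges from $v$ to $N'(v')$, and to the pairs of red edges from $v$ and $v'$ to a common head outside $W$. Take $K=2\Delta$ and $z=\theta t/\log t$. A copy never uses both edges of such a pair, since a vertex of $T$ has only one parent.

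\medskip\noindent\textbf{Property (T3).}
We may assume that $v$ satisfies (T1). We may also assume that every vertex within distance $s+1$ of $v$ satisfies (T1) for the blue links inside the chain, because $d^{s+2}\exp(-\Omega(s^4))$ is negligible.

Now expose the matchings, and follow them in both directions from one of the neighbors of $v$ in question. Each step fails with probability at most $3s^{-2}$. So this neighbor lies on a strand with probability at least $1-3/s$. The matchings for the $s^3$ values of $g$ are independent, and by (T1) each value accounts for at most a $2/s^3$ fraction of the neighbors. By Hoeffding's inequality, (T3) fails with probability at most $e^{-s/2}$, which is negligible.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{rare} and Lemma~\ref{one copy}(d), each attempt succeeds with probability $1-o(1)$. Hence in some outcome at least $(1-o(1))(1-\eps)N\geq(1-4\eps)n$ attempts succeed.

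No edge of the pool is used twice. A black edge used by a hub $x$ placed at $u\in V_b$ leads to $V_{b+j}$ for some $j\in J_x$. The sets $J_x$ are disjoint, and the negative of a nonzero residue is a nonresidue. So the edge determines the token $(x,u)$, which is used at most once. Thus the copies are edge-disjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small degree}]
Every graph with more than $tn$ edges has a subgraph of minimum degree at least $t$, and so contains $T$. If $d\geq2t/\eps$, we can therefore remove copies greedily until at most $\eps e(G)$ edges remain. After rescaling $\eps$, it is enough to cover a $1-O(\eps)$ fraction of the edges when $t'\leq d\leq2t/\eps$.

Run the same process with $S$ empty. There are then no hubs, satellites, inner chains or tokens, and no yellow or black edges. The root is the only ordinary vertex of rank $1$, and its virtual edge is red. We omit the sets $V_b$ and the uncoloring, and take $F=V(G)\setminus W$, of density $1-\eps$. Then \eqref{pair} holds by independence.

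The equality $d=2t'$ was used only for the satellites, for the tokens and in \eqref{room}. Elsewhere we needed just $d=\Theta(t)$. The left side of \eqref{room} is now less than $1-2\eps$, so the cells fit into $F$. Hence we obtain $(1-o(1))(1-\eps)N$ edge-disjoint copies. They cover $(1-O(\eps))nd/2$ edges.
\end{proof}

\section{Open problems}\label{open}

Our integral results are asymptotic, and they do not settle Conjecture~\ref{GH} exactly. Its bipartite half is covered fractionally by Corollary~\ref{fractional}, and asymptotically by Theorem~\ref{small degree} for trees of maximum degree at most $t^{0.99}$. The remaining trees are a natural next step.

\begin{Prob}
Does Theorem~\ref{small degree} hold for all trees if $G$ is bipartite?
\end{Prob}

For the simple random walk on a graph of minimum degree $\delta\geq t$, inequality \eqref{entropy} reads
$$\inj(T,G)\geq\frac{(\delta)_t}{\delta^t}\cdot2e(G)\prod_vd_v^{(t-1)d_v/(2e(G))}.$$
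Apart from the first factor, this is the degree sequence bound of \cite{cl}. It would be interesting to know whether the cost of injectivity can be charged to each vertex according to its own degree.

\begin{Prob}
Is it true that every graph of minimum degree at least $t$ satisfies
$$\inj(T,G)\geq2e(G)\prod_v\bigl((d_v-1)_{t-1}\bigr)^{d_v/(2e(G))}\,?$$
\end{Prob}

\end{document}
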